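\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\mech}{\mathcal{M}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bids}{\mathbf{b}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\High}{\mathrm{High}}
\newcommand{\eps}{\epsilon}

\title{Correlated Types Separate Auctions from Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the expected welfare of an allocation algorithm can always be recovered at an equilibrium of some auction with comparable communication. With independent types it can. We show that with correlated types it cannot. There is a prior over $n$-bidder combinatorial auctions on which a short three-round protocol is nearly optimal, yet every Bayes-Nash equilibrium of every auction with nonnegative payments, voluntary participation and at most $2^n$ bits of communication obtains an $O(1/n)$ fraction of the optimal welfare. The bound is unconditional, allows the auction to know the prior, and is tight. If the auction may pay out $\beta$ times the welfare in subsidies, the fraction that can be guaranteed is $\Theta(\min\{1,(1+\beta)/n\})$.
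\end{abstract}

\section{Introduction}

Algorithmic mechanism design asks how much of an algorithm's performance survives when its input is held by self-interested agents. The standard test case is welfare maximization. If computation and communication are free then nothing is lost, since the VCG mechanism finds an optimal allocation in dominant strategies. If they are limited then truthfulness has a cost, and on some problems efficient truthful mechanisms are far weaker than efficient algorithms \cite{PSS08,DV12}.

Two lines of work avoid this cost by settling for Bayes-Nash equilibrium. The first studies auctions built from particular algorithms. Lucier and Borodin \cite{LB10} showed that a greedy $c$-approximation yields an auction with price of anarchy close to $c$, and that a bound of $O(c)$ holds for non-adaptive greedy algorithms even when types are correlated. They asked which other algorithms can be converted into auctions, and how far the result for correlated types extends. The second line, begun by Hartline and Lucier \cite{HL10}, converts an arbitrary algorithm into a Bayesian incentive compatible mechanism with essentially the same expected welfare. These conversions resample each bidder's type separately, and so they need types to be independent.

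Both lines suggest that, at equilibrium, mechanism design may be no harder than algorithm design. We consider the weakest form of this hope. Suppose that an efficient algorithm has high expected welfare under some prior. Must there be an efficient auction, of any format and designed with knowledge of the prior, that has even one equilibrium of comparable welfare?

We show that the answer is no, and that the loss can be as large as possible. We then determine, up to a constant factor, how much money the auctioneer must spend to avoid it.

Section~\ref{sec:prelim} describes the model. Section~\ref{sec:hard} constructs the hard prior, and Section~\ref{sec:lower} proves the lower bounds. Section~\ref{sec:upper} gives matching upper bounds, and Section~\ref{sec:concl} lists open problems.

\subsection{Our Results}

We measure efficiency by communication. A mechanism may be randomized and interactive, it may be tailored to the prior, and all parties have unlimited computing power. Our main result is the following separation.

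\medskip
\noindent\textbf{Theorem (informal):} There is a correlated prior over combinatorial auctions with $n$ bidders and $O(n^3\log n)$ items on which a protocol using $O(n^2\log n)$ bits obtains $99\%$ of the optimal expected welfare. In any auction with nonnegative payments and voluntary participation, every Bayes-Nash equilibrium with expected communication at most $2^n$ obtains an $O(1/n)$ fraction of the optimal expected welfare.
\medskip

A second-price auction for the bundle of all items obtains a $1/n$ fraction. So on this prior an exponential amount of communication improves on the trivial auction by only a constant factor, although the allocation problem itself is easy. The theorem bounds the \emph{best} equilibrium. It therefore applies to the price of stability as well as the price of anarchy, and to truthful-in-expectation and Bayesian incentive compatible mechanisms. In particular, the known Bayesian reductions have no extension to correlated types in this model.

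Correlation usually helps a designer, who can use side bets to detect lies \cite{CM88}. We show that side bets do not remove the separation. If payments may be arbitrarily large and of either sign, and the auction need only break even in expectation, a variant of our prior still limits every equilibrium to an $O(1/\sqrt n)$ fraction of the optimum.

Correlation is essential to both bounds: with independent types, no welfare need be lost (Proposition~\ref{prop:indep}). With correlated types, lost welfare can be bought back, at a rate that we determine.

\medskip
\noindent\textbf{Theorem (informal):} Suppose that the auction may pay the bidders $\beta$ times the welfare. Then the fraction of an algorithm's expected welfare that can be guaranteed at equilibrium is $\Theta(\min\{1,(1+\beta)/n\})$. For $\beta\ge1$ this is achieved at every equilibrium of a mechanism that does not know the prior.
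\medskip

The hard prior describes a joint project that succeeds only if the bidders contribute nearly all they can. Each bidder slightly prefers to hold something back, and can pretend to have less to give. A bidder's contribution is a piece of information needed to locate the project among exponentially many decoys. With unlimited communication the auctioneer could locate the project without that piece, and VCG prices would be available. With limited communication only a few bidders can be allowed to hold back. The others must be induced to reveal their information, and the information rents exceed their values.

We stress that our benchmark is the performance of the algorithm under the prior, as in \cite{HL10}. Our protocol is not a good approximation on every valuation profile, so there is no conflict with the worst-case bounds of \cite{LB10}.

\subsection{Related Work}

The results of Lucier and Borodin were generalized through smoothness \cite{ST13} and extended to relax-and-round algorithms \cite{DKT15}. Correlation is known to harm particular formats, such as simultaneous item auctions \cite{BR11,FFGL13}. Roughgarden \cite{R14} bounded the price of anarchy of all simple auctions from below. His bounds derive from the hardness of the allocation problem, so they do not apply when that problem is easy.

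The reduction of \cite{HL10} was extended to multi-dimensional independent types in \cite{HKM11,BH11,DHKN17}. Black-box reductions are impossible in general for dominant strategies \cite{CIL12}. Gergatsouli, Lucier and Tzamos \cite{GLT19} showed that a Bayesian reduction may need exponentially many queries even for one bidder. That obstacle disappears if the bidder herself searches for her best report. Our bound allows the bidders any such search.

In the communication model, truthful auctions have been separated from algorithms by a constant factor \cite{AKSW20}, and stronger bounds are known for dominant-strategy implementation \cite{DRV22,Q26}. Fadel and Segal \cite{FS09} showed that Bayesian implementation of a prescribed decision rule can have exponential overhead; see \cite{RSTWZ21,DR21} for ex post implementation. To our knowledge, no earlier result separates the welfare of efficient algorithms from that of all equilibria of all efficient auctions.

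We borrow several tools. Our bundles are in the style of Nisan \cite{N02}, and Lemma~\ref{lem:plant} is a corruption argument of the kind used for set disjointness \cite{BFS86,Raz92}. The rent calculation follows Myerson \cite{M81} and resembles the public-good impossibility of Mailath and Postlewaite \cite{MP90}. The noise in our threshold is that of differential privacy \cite{DMNS06}. Proposition~\ref{prop:indep} applies the idea of the dynamic pivot mechanism \cite{BV10}, and we include it only for comparison. The mechanism of Section~\ref{sec:subsidy} combines Groves payments \cite{G73}, rare audits in the spirit of \cite{AM92}, and contagion through private signals as in global games \cite{CvD93,FMP03}. Its analysis adapts the shift argument used for spatially coupled codes \cite{YJNP14}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Combinatorial Auctions}

There are $n$ bidders and a set $M$ of $m$ items. The \emph{type} of bidder $i$ is a monotone valuation $v_i:2^M\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$. An \emph{allocation} is a list $(x_1,\dots,x_n)$ of disjoint bundles, and its \emph{welfare} is $\sum_i v_i(x_i)$. The type profile is drawn from a commonly known prior $\F$ with finite support, which need not be a product distribution. We write $\OPT$ for the expected optimal welfare.

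\subsection{Protocols and Mechanisms}

An algorithm is modelled as a finite \emph{protocol} $\alg$ in which obedient bidders write bits on a shared board. The next speaker, the stopping time and the allocation are determined by the board and by public coins. The protocol prescribes each bit as a function of these and of the speaker's valuation. Its \emph{cost} is the maximum number of bits written, and $SW(\alg)$ is its expected welfare under $\F$.

A \emph{mechanism} is a finite interaction run by an auctioneer who has private coins. The auctioneer may send private messages of any length, and may ask any bidder for a bit. He ends by choosing an allocation and a payment $p_i\in\mathbb R$ from each bidder. All of his decisions depend only on his coins and the bits he has received. Messages between bidders are relayed through him. Sealed-bid, ascending and posted-price auctions are special cases.

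A \emph{strategy} $b_i$ determines each bit of bidder $i$ from her valuation, her private coins and the messages she has received. We use one standard fact: once all strategies and coins are fixed, the valuation profiles that produce a given sequence of bits form a product set.

\subsection{Equilibria}

The utility of bidder $i$ is $v_i(x_i)-p_i$. A strategy profile $\bids$ is a \emph{Bayes-Nash equilibrium} (BNE) if no bidder, of any type in the support, can raise her expected utility by changing her strategy. We write $SW(\bids)$ for its expected welfare. Its \emph{communication} is the expected number of bits sent by the bidders.

A BNE is \emph{individually rational} if every type in the support has nonnegative expected utility. This is automatic when bidders can withdraw. Write $p^+=\max\{p,0\}$ and $p^-=\max\{-p,0\}$. We say that $\bids$ has
\begin{itemize}
\item \emph{subsidy at most $\beta$} if $\E[\sum_i p_i^-]\le\beta\cdot SW(\bids)$, and
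\item \emph{deficit at most $\beta$} if $\E[-\sum_i p_i]\le\beta\cdot SW(\bids)$.
\end{itemize}
An auction with nonnegative payments has subsidy $0$. A bound on the deficit is a weaker requirement, as it allows large payments in both directions.

\section{A Hard Prior}
\label{sec:hard}

Throughout Sections~\ref{sec:hard} and~\ref{sec:lower}, fix $\eps\in(0,1/2]$, $\beta\ge0$ and $n\ge8(1+\beta)/\eps$. Let
\[
\lambda=\frac{\eps}{8(1+\beta)},\qquad q=1-\lambda,\qquad K=n^2,\qquad Y=\{0,\dots,K\}^n,\qquad N=|Y|,\qquad r=N^6,\qquad s=r^2 .
\]
Note that $1/n\le\lambda\le1/16$. We think of $y\in Y$ as a vector of contributions to a project, and write $|y|=\sum_iy_i$.

\subsection{Labels and Bundles}

There are two kinds of \emph{labels}. A \emph{project} is a triple $(y,j,\sigma)\in Y\times\mathbb Z_r\times[s]$. A \emph{receipt} is a triple $(i,y,a)\in[n]\times Y\times\mathbb Z_r$. Receipts serve only to record a bidder's private information in her valuation. Identify the labels with distinct binary strings of length $L=O(n\log n)$.

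There is an item $(i,i',t,c)$ for every pair of bidders $i<i'$, every $t\in[L]$ and every $c\in\{0,1\}$. Thus $m=O(n^3\log n)$. For a label $\ell$, let
\[
B_i(\ell)=\{(i,i',t,\ell_t): i'>i,\ t\in[L]\}\ \cup\ \{(i',i,t,1-\ell_t): i'<i,\ t\in[L]\}.
\]
For distinct bidders $i$ and $i'$,
\begin{equation}
\label{eq:disjoint}
B_i(\ell)\cap B_{i'}(\ell')=\emptyset\quad\text{if and only if}\quad\ell=\ell'.
\end{equation}
Bidder $i$ will have a weight $w_i(\ell)\in\{0,1,1+\eps\}$ for each label. Her valuation is
\[
v_i(S)=\max\bigl(\{0\}\cup\{w_i(\ell):B_i(\ell)\subseteq S\}\bigr).
\]
The bundles $B_i(\ell)$ are distinct and have equal size, so $v_i(B_i(\ell))=w_i(\ell)$.

\subsection{Types}

The weights are generated from three ingredients.

\paragraph{Depths.} Each bidder independently draws a \emph{depth} $d_i\in\{0,\dots,K\}$, with $\Pr[d_i\ge k]=q^k$ for $0\le k\le K$. This is the most that she can contribute.

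\paragraph{Threshold.} A project will be valuable only if $|y|\ge\theta$. We use two choices of $\theta$, which give two priors.
\begin{itemize}
\item In $\F_1$, let $\theta=|d|-\kappa+\gamma$. Here $\kappa=\lceil\ln(1/\eps)/\lambda\rceil$, and $\gamma$ is an independent integer with $\Pr[\gamma=g]$ proportional to $q^{|g|}$.
\item In $\F_2$, let $\theta$ be the constant $\E|d|-\Delta$, where $\Delta=\sqrt{n/\eps}/\lambda$.
\end{itemize}

\paragraph{Keys.} Independently of $(d,\theta)$, and independently for each $y\in Y$, draw uniform \emph{shares} $a_1^y,\dots,a_n^y\in\mathbb Z_r$ and a uniform symbol $\sigma^y\in[s]$. Let $J^y=\sum_ia_i^y \bmod r$. For each $i$ draw a \emph{table} $X_i^y:\mathbb Z_r\to[s]$ with $X_i^y(J^y)=\sigma^y$ and all other entries independent and uniform. Write $\omega$ for the collection of all shares and tables.

\medskip
We say that bidder $i$ \emph{holds} $y$ if $y_i\le d_i$. For each $y$ that she holds:
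\begin{itemize}
\item the receipt $(i,y,a_i^y)$ has weight $1+\eps$;
\item if $|y|\ge\theta$, then for each $j\in\mathbb Z_r$ the project $(y,j,X_i^y(j))$ has weight $1$ if $y_i=d_i$, and weight $1+\eps$ if $y_i<d_i$.
\end{itemize}
All her other weights are $0$. Her receipts show that her valuation determines her depth and her shares of the vectors she holds.

\subsection{The Allocation Problem Is Easy}

\begin{lemma}
\label{lem:easy}
Under both priors $\OPT\le(1+\eps)n$, and there is a three-round protocol $\alg$ of cost $O(n^2\log n)$ with $SW(\alg)\ge(1-\eps)n$.
\end{lemma}

\begin{proof}
No value exceeds $1+\eps$, which gives the first claim. In the protocol, the bidders first announce their depths. Every bidder holds the vector $d$, so next they announce their shares $a_i^d$, which determine $J^d$. Finally bidder $1$ announces the symbol $\sigma$ with $w_1(d,J^d,\sigma)=1$, or an arbitrary symbol if there is none. Bidder $i$ receives $B_i(d,J^d,\sigma)$. This is an allocation by \eqref{eq:disjoint}. If $|d|\ge\theta$ then $\sigma=\sigma^d$, and every bidder has value $1$.

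It remains to check that $\Pr[|d|<\theta]\le\eps$. Under $\F_1$ this probability is $\Pr[\gamma>\kappa]\le q^\kappa\le\eps$. For $\F_2$, note that $d_i$ is a geometric variable capped at $K$, so its variance is at most $1/\lambda^2$. Chebyshev's inequality gives the bound $n/(\lambda\Delta)^2=\eps$.
\end{proof}

\section{Lower Bounds for All Mechanisms}
\label{sec:lower}

We can now state our main theorems. Each should be compared with the welfare $(1-\eps)n$ of Lemma~\ref{lem:easy}.

\begin{theorem}
\label{thm:main}
Under $\F_1$, let $\bids$ be an individually rational BNE of any mechanism, with communication at most $2^n$ and subsidy at most $\beta$. Then
\[
SW(\bids)\le72\,(1+\beta)\,\frac{\ln(1/\eps)}{\eps}.
\]
\end{theorem}

\begin{theorem}
\label{thm:deficit}
Under $\F_2$, let $\bids$ be an individually rational BNE of any mechanism, with communication at most $2^n$ and deficit at most $\beta$. Then
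\[
SW(\bids)\le56\,(1+\beta)\,\frac{\sqrt n}{\eps^{3/2}}.
\]
\end{theorem}

In a run of a mechanism, let $\High$ be the number of bidders who obtain value $1+\eps$. Let $\Low$ be the number who obtain value exactly $1$ and have depth less than $K$. We bound these separately. The first bound uses only incentives, and the second uses only communication.

\begin{lemma}
\label{lem:rent}
Let $\bids$ be an individually rational BNE, with subsidy at most $\beta$ under $\F_1$ or deficit at most $\beta$ under $\F_2$. Then $\E[\Low]\le SW(\bids)/2$.
\end{lemma}

\begin{lemma}
\label{lem:comm}
Under either prior, any strategy profile with communication at most $2^n$ has $\E[\High]\le\E[(|d|-\theta)^+]+2$.
\end{lemma}

We first derive the theorems from these lemmas.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:deficit}]
The expected number of bidders of depth $K$ is $nq^K\le ne^{-n}\le1$. Hence $SW(\bids)\le\E[\Low]+1+\frac32\E[\High]$. By the two lemmas,
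\[
SW(\bids)\le2+3\,\E[\High]\le3\,\E[(|d|-\theta)^+]+8.
\]
Under $\F_1$ we have $\E|\gamma|=2q/(1-q^2)\le1/\lambda$, so
\[
\E[(|d|-\theta)^+]\le\kappa+\frac1\lambda\le\frac{\ln(1/\eps)+1}{\lambda}+1 .
\]
Since $1/\lambda\ge16$ and $\ln(1/\eps)\ge2/3$, it follows that $SW(\bids)\le(3\ln(1/\eps)+4)/\lambda\le9\ln(1/\eps)/\lambda$.

Under $\F_2$ the variance bound above gives $\E[(|d|-\theta)^+]\le\sqrt n/\lambda+\Delta\le2\Delta$. So $SW(\bids)\le6\Delta+8\le7\Delta$. Substituting the values of $\lambda$ and $\Delta$ gives both theorems.
\end{proof}

\subsection{Information Rents}

The only deviation we need is for a bidder to understate her depth by one.

\begin{proof}[Proof of Lemma~\ref{lem:rent}]
Fix a bidder $i$. Let $v_i^k$ be the valuation that she has when her depth is $k$; it is a function of $\theta$ and $\omega$. For $k<K$ she can compute $v_i^k$ from $v_i^{k+1}$. To do so she zeroes the weights of the labels with $y_i=k+1$, and lowers to $1$ the positive weights of the projects with $y_i=k$. Every label of positive weight at depth $k$ has weight $1+\eps$ at depth $k+1$. Therefore, for every bundle $S$,
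\begin{equation}
\label{eq:gain}
v_i^{k+1}(S)\ \ge\ v_i^k(S)+\eps\cdot\mathbf 1[v_i^k(S)=1].
\end{equation}
Define the following equilibrium quantities, each conditioned on $d_i=k$:
\[
R_k=\E[v_i(x_i)+p_i^-],\qquad P_k=\E[p_i^+],\qquad U_k=R_k-P_k,\qquad h_k=\Pr[v_i(x_i)=1].
\]
Thus $U_k$ is her expected utility at depth $k$, and $U_k\ge0$ by individual rationality. Let $\Low_i$ be her contribution to $\Low$. Since $\Pr[d_i=k]=\lambda q^k$ for $k<K$, we have $\E[\Low_i]=\sum_{k<K}\lambda q^kh_k$. Summation by parts gives
\begin{equation}
\label{eq:abel}
\E[U_{d_i}]=U_0+\sum_{k<K}\Pr[d_i>k]\,(U_{k+1}-U_k)\ \ge\ \sum_{k<K}q^{k+1}(U_{k+1}-U_k).
\end{equation}

Suppose that at depth $k+1$ she plays the equilibrium strategy of $v_i^k$. The outcome is then a function of $(d_{-i},\theta,\omega)$ and the coins. It is the same function as when her depth really is $k$, because the other valuations do not depend on $d_i$ once $\theta$ is given. Only the law of $(d_{-i},\theta,\omega)$ can differ between the two cases.

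Under $\F_2$ the two laws are equal. By \eqref{eq:gain} and the equilibrium condition, $U_{k+1}\ge U_k+\eps h_k$. So \eqref{eq:abel} gives
\[
\E[U_{d_i}]\ge\frac{q\eps}{\lambda}\,\E[\Low_i]\ge6(1+\beta)\,\E[\Low_i].
\]
The total expected utility is $SW(\bids)-\E[\sum_ip_i]\le(1+\beta)SW(\bids)$. Summing over $i$ proves the claim for $\F_2$.

Under $\F_1$, raising $d_i$ by one shifts $\theta$ by one. The ratio of the two laws therefore lies in $[q,1/q]$ at every point. Applying the lower bound to what she receives and the upper bound to what she pays,
\[
U_{k+1}\ \ge\ q(R_k+\eps h_k)-\frac{P_k}{q}\ =\ \frac{U_k}{q}+q\eps h_k-\frac{1-q^2}{q}R_k\ \ge\ U_k+q\eps h_k-\frac{2\lambda}{q}R_k .
\]
Substituting into \eqref{eq:abel},
\[
\E[R_{d_i}]\ \ge\ \E[U_{d_i}]\ \ge\ \frac{q^2\eps}{\lambda}\,\E[\Low_i]-2\,\E[R_{d_i}].
\]
As $q^2\ge3/4$, this gives $6(1+\beta)\E[\Low_i]\le3\,\E[R_{d_i}]$. The bound on the subsidy says that $\sum_i\E[R_{d_i}]\le(1+\beta)SW(\bids)$. Summing over $i$ proves the claim for $\F_1$.
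\end{proof}

\subsection{Hidden Projects}

Call $y$ \emph{locked} if some bidder does not hold it. A locked vector may still have a project that many bidders value. We show that no short interaction can find one. The key step is that a common entry planted in random tables cannot even be detected.

\begin{lemma}
\label{lem:plant}
Suppose that each of at most $n$ players has a table $X_i:\mathbb Z_r\to[s]$. Under $\mu_0$ all entries are independent and uniform. Under $\mu_1$ a uniform position $j$ is set to the same uniform symbol $\sigma$ in every table, and the other entries are independent and uniform. Consider a partition of the inputs into at most $2^C$ product sets, and let $\delta\in(0,1)$. Then the distributions that $\mu_0$ and $\mu_1$ induce on the parts have total variation distance at most
\[
\delta+\sqrt{n(C+\ln(1/\delta))/r}.
\]
\end{lemma}

\begin{proof}
The parts $Q$ with $\mu_0(Q)<\delta2^{-C}$ have total $\mu_0$-measure at most $\delta$. Let $Q=\prod_iQ_i$ be any other part. Let $\nu_{ij}$ be the law of $X_i(j)$ when $X_i$ is uniform on $Q_i$, and let $D_{ij}$ be its Kullback-Leibler divergence from the uniform law on $[s]$. By subadditivity of entropy, $\sum_jD_{ij}\le\ln(s^r/|Q_i|)$. Hence
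\[
\sum_{i,j}D_{ij}\le\ln\frac1{\mu_0(Q)}\le C+\ln(1/\delta).
\]
The tables are independent given $(j,\sigma)$. By Bayes' rule,
\[
\frac{\mu_1(Q)}{\mu_0(Q)}=\E_{j,\sigma}\Bigl[\prod_is\,\nu_{ij}(\sigma)\Bigr]\ \ge\ 1-\sum_i\E_{j,\sigma}\bigl[(1-s\,\nu_{ij}(\sigma))^+\bigr].
\]
For fixed $i$ and $j$, the quantity $\E_\sigma[(1-s\,\nu_{ij}(\sigma))^+]$ is the total variation distance of $\nu_{ij}$ from uniform. By Pinsker's inequality it is at most $\sqrt{D_{ij}}$. By the Cauchy-Schwarz inequality,
\[
\frac{\mu_1(Q)}{\mu_0(Q)}\ \ge\ 1-\frac1r\sum_{i,j}\sqrt{D_{ij}}\ \ge\ 1-\sqrt{\frac{n(C+\ln(1/\delta))}{r}} .
\]
The lemma follows by summing $(\mu_0(Q)-\mu_1(Q))^+$ over all parts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comm}]
We first modify the interaction. If the bidders are about to exceed $4n2^n$ bits, stop and allocate nothing. By Markov's inequality this happens with probability at most $1/(4n)$, so it lowers $\E[\High]$ by at most $1/4$. At the end, tell each bidder her bundle and have her announce, correctly, whether it has value $1+\eps$. The modified interaction uses at most $5n2^n\le N$ bits, and these bits determine $\High$. From now on we condition on $d$, $\theta$ and all the coins.

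Consider the \emph{scrambled} experiment in which, for every locked $y$, the tables of the bidders who hold $y$ are replaced by independent uniform tables. Valuations are computed from shares and tables by the same rule as before. We pass from the real experiment to the scrambled one by treating the locked vectors one at a time.

When treating $y$, condition on the data of all other vectors and on the shares of the bidders who hold $y$. Some bidder does not hold $y$, and her share does not enter any valuation. So $J^y$ is still uniform. The tables of the holders therefore have law $\mu_1$ before this step and law $\mu_0$ after it. The possible bit sequences partition these tables into at most $2^N$ product sets. By Lemma~\ref{lem:plant} with $C=N$ and $\delta=N^{-2}$, the law of the bits moves by at most
\[
N^{-2}+\sqrt{2nN/N^6}\le2N^{-2}
\]
in total variation. There are at most $N$ steps, so scrambling changes $\E[\High]$ by at most $2n/N\le1/4$.

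It remains to bound $\High$ in the scrambled experiment. Say that there is a \emph{collision} if, for some locked $y$, the tables of two holders agree at some position. This has probability at most $Nrn^2/s\le1/(4n)$, so it contributes at most $1/4$ to $\E[\High]$.

Suppose that there is no collision and that $\High\ge2$. For each bidder with value $1+\eps$, choose a label that attains this value. By \eqref{eq:disjoint} these labels are all the same. The common label is not a receipt, since a receipt is valued by one bidder only. So it is a project $(y,j,\sigma)$ with $|y|\ge\theta$. Two holders of $y$ have the entry $\sigma$ at position $j$, so $y$ is not locked. That is, $y_i\le d_i$ for every $i$. Each bidder counted by $\High$ has $y_i<d_i$, and hence
\[
\High\le|d|-|y|\le|d|-\theta.
\]
Thus $\High\le1+(|d|-\theta)^+$ whenever there is no collision. Adding the three errors of $1/4$ completes the proof.
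\end{proof}

\section{Matching Upper Bounds}
\label{sec:upper}

A second-price auction for the bundle $M$ has a truthful equilibrium with welfare at least $\OPT/n$. So Theorem~\ref{thm:main} is tight for constant $\beta$. We now show that correlation is necessary for both lower bounds, and that the dependence on $\beta$ in Theorem~\ref{thm:main} is also tight.

\subsection{Independent Types}

\begin{proposition}
\label{prop:indep}
Suppose that $\F$ is a product distribution and $\alg$ is a protocol of cost $C$. Then some mechanism with nonnegative payments has an individually rational BNE $\bids$ with communication at most $C$ and $SW(\bids)\ge SW(\alg)$.
\end{proposition}

\begin{proof}
Fix the coins of $\alg$ so that its expected welfare does not fall. This gives a binary tree, which the mechanism runs. Let $\bids$ be a pure strategy profile for this tree that maximizes expected welfare.

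Fix a bidder $i$. For a node $u$, let $\mathcal E_u$ be the event that the other bidders, playing $\bids_{-i}$, would write their bits on the path to $u$. For nodes with $\Pr[\mathcal E_u]>0$, define $\Psi(u)$ backwards. At a leaf, it is the expected total value of the other bidders given $\mathcal E_u$. At a node of another bidder, it is the expected value of $\Psi$ at the next node given $\mathcal E_u$. At a node of bidder $i$, it is the larger of the values at the two children. When bidder $i$ moves from $u$ to $u'$ she is charged $\Psi(u)-\Psi(u')\ge0$, or nothing if $\Pr[\mathcal E_u]=0$.

By independence, whatever her type and strategy, the law of the other types upon reaching $u$ is their law given $\mathcal E_u$. So the changes in $\Psi$ at the other bidders' nodes have mean zero. Her expected payment is therefore $\Psi(\mathrm{root})$ minus the expected value of the others, and her expected utility is the expected welfare minus a constant. By the choice of $\bids$, it is a BNE. She can avoid all charges by always moving to the child with larger $\Psi$, so it is individually rational.
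\end{proof}

\subsection{Correlated Types with Subsidies}
\label{sec:subsidy}

In this subsection all values are integers in $\{0,\dots,V\}$.

\begin{theorem}
\label{thm:upper}
For any protocol $\alg$ of cost $C$, any $k\in[n]$ and any $\eta\in(0,1)$, there is a mechanism $\mech_k(\alg)$, not depending on the prior, with the following property. Under every prior, every BNE $\bids$ is individually rational, has subsidy at most $k$, has communication at most $C+n\lceil\log_2(V+1)\rceil+1$, and satisfies
\[
SW(\bids)\ \ge\ \frac kn\,SW(\alg)-\eta\cdot\OPT.
\]
\end{theorem}

The game is finite, so an equilibrium exists. Taking $k=\min\{n,\lfloor\beta\rfloor\}$ for $\beta\ge1$ matches Theorem~\ref{thm:main} up to a constant factor when $\eps$ is fixed. The error $\eta$ can be made as small as we like without changing the communication bound.

Groves payments give all bidders a common objective, but they leave equilibria in which the bidders coordinate badly. To remove these, the mechanism gives each bidder a private signal. Bidders with the highest signal, which is very rare, are audited so often that they report truthfully. Every other bidder can choose to act as if her signal were one step higher. The sum of these deviations carries the welfare of truthful play to typical signals.

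Let
\[
\delta_1=\frac{\eta}{2^{m+1}V},\quad D=\Bigl\lceil\frac{11n^22^mV^2}{\delta_1}\Bigr\rceil,\quad T=nD^6-1,\quad\tau=D^6-D^4,\quad\alpha=\frac1{nD^5},\quad\delta_2=\frac{\alpha}{nD}.
\]
Let $\pi(t)=\alpha(1-\alpha)^{T-t}/(1-(1-\alpha)^{T+1})$, a distribution on $\{0,\dots,T\}$. Let $z(t)\in\mathbb N^n$ be the random vector obtained from $0$ by $t$ steps, each of which increments a uniformly random coordinate. To \emph{test} a declared value $\hat v$ for a bundle $S$ is to draw a price uniformly from $\{\frac12,\frac32,\dots,V-\frac12\}$, and to sell $S$ to that bidder at this price if $\hat v$ exceeds it. In a test, the true value is optimal at every price, and any other integer loses at least $1/(2V)$ in expectation. The mechanism is given in Figure~\ref{fig:mech}.

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.93\linewidth}
\textbf{Mechanism} $\mech_k(\alg)$
\medskip\hrule\medskip
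Announce a uniformly random set $G$ of $k$ bidders. Then secretly choose one of three modes.

\medskip
\textbf{Main mode} (probability $1-\delta_1-\delta_2$).
\begin{enumerate}
\item Draw $t\sim\pi$ and $z=z(t)$. Privately send bidder $i$ the signal $\min\{z_i,\tau\}$.
\item Each bidder with signal $\tau$ reports a value for every bundle. The auctioneer acts for her from then on, following $\alg$ on this report, and does not reveal that he is doing so.
\item Run $\alg$, obtaining $(x_1,\dots,x_n)$. Each bidder $i$ privately declares a value $\hat v_i\in\{0,\dots,V\}$ for $x_i$.
\item Each $i\in G$ receives $x_i$ and is paid $\sum_{j\in G\setminus\{i\}}\hat v_j$. Each $i\notin G$ receives no items and is paid $\frac1n\sum_{j\in G}\hat v_j$.
\end{enumerate}
\textbf{Report audit} (probability $\delta_1$). Send the signal $\tau$ to a uniformly random bidder and collect her report. Test the reported value of a uniformly random bundle.

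\medskip
\textbf{Declaration audit} (probability $\delta_2$). Send a uniformly random signal in $\{0,\dots,\tau-1\}$ to a uniformly random bidder $i$. Run step 3 with her, using fair coin flips for the bits of all other bidders. Test her declared value for $x_i$.
\end{minipage}}
\caption{The subsidized mechanism. In an audit, the other bidders receive nothing and pay nothing. On a report that is not a valuation, the auctioneer writes arbitrary fixed bits.}
\label{fig:mech}
\end{figure}

\begin{lemma}
\label{lem:signals}
We have $(1-\alpha)^{T+1}\le1/D$. In the main mode, each bidder has signal $\tau$ with probability at most $5/D$. With probability at least $1-1/D$, every coordinate of $z(T+1)$ is at least $\tau$.
\end{lemma}

\begin{proof}
First, $(1-\alpha)^{T+1}\le e^{-D}\le1/D$, and so $\pi(t)\le2\alpha$ for all $t$. For $t\le T+1$, the variable $z_i(t)$ has mean $t/n$ and variance at most $D^6$. It therefore deviates from its mean by $D^4$ or more with probability at most $D^{-2}$. The last $2nD^4$ values of $t$ have total probability at most $4/D$, and for earlier $t$ the mean is at most $\tau-D^4$. This proves the second claim. At $t=T+1$ the mean is $\tau+D^4$, and a union bound over the $n\le D$ bidders proves the third.
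\end{proof}

\begin{lemma}
\label{lem:truth}
In every BNE, each type in the support reports truthfully on receiving signal $\tau$. On any other signal she declares her value truthfully, whatever bits the other bidders write.
\end{lemma}

\begin{proof}
Condition on $G$, and consider a pure strategy that this type uses with positive probability.

Suppose that it gives a false report. Her utility in the main mode always lies in $[0,nV]$, so by Lemma~\ref{lem:signals} correcting the report costs her at most $5nV/D$ there. In the report audit it gains her at least $\frac{\delta_1}{n}\cdot2^{-m}\cdot\frac1{2V}$. This is larger, by the choice of $D$, which is a contradiction.

Her declaration has no effect on her own utility in the main mode. Every view that she can have when declaring, given her own strategy, arises with positive probability in the declaration audit. There a false declaration is strictly worse than a true one.
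\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix a prior and a BNE, and condition on $G$. Write $W=\sum_{i\in G}v_i(x_i)$. By Lemma~\ref{lem:truth}, in the main mode bidder $i$ has utility $W$ if $i\in G$ and $W/n$ otherwise, and the total paid out is at most $kW$. In an audit, her utility and her payment are both nonnegative. This proves individual rationality and the bound on the subsidy. A report has at most $2^mV$ bits, and the expected number of reports is at most $\delta_1+5n/D\le2\delta_1$. This proves the bound on communication.

For $z\in\mathbb N^n$, let $\Phi(z)$ be the expectation of $W$ in the main mode when each bidder $i$ plays her equilibrium strategy for the signal $\min\{z_i,\tau\}$. Let $f_t=\E[\Phi(z(t))]$ and $\bar f=\sum_t\pi(t)f_t$. Then $\bar f$ is the expected welfare in the main mode, and $0\le f_t\le\OPT$ for all $t$.

Consider the following deviation of bidder $i$. On a signal below $\tau-1$, she plays as if her signal were one higher. On signal $\tau-1$, she follows $\alg$ obediently. On signal $\tau$, she reports truthfully as before. She always declares truthfully. By Lemma~\ref{lem:truth}, obedient play is exactly what the auctioneer does for her on signal $\tau$, and the others still declare truthfully. So in the main mode the deviation replaces $\Phi(z)$ by $\Phi(z+e_i)$, where $e_i$ is the $i$th unit vector. It does not affect the report audit, and it costs her at most $\delta_2\E[v_i(M)]\le\delta_2\OPT$ in the declaration audit. The main mode has probability at least $1/2$, and her utility there is $W$ or $W/n$. The equilibrium condition therefore gives
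\[
\sum_{t=0}^T\pi(t)\,\E\bigl[\Phi(z(t)+e_i)-\Phi(z(t))\bigr]\ \le\ 2n\delta_2\OPT=\frac{2\alpha}{D}\OPT.
\]
Adding $e_i$ to $z(t)$ for a uniformly random $i$ produces $z(t+1)$. Averaging over $i$, we obtain
\[
\sum_{t=0}^T\pi(t)(f_{t+1}-f_t)\le\frac{2\alpha}{D}\OPT.
\]
Since $\pi(t-1)=(1-\alpha)\pi(t)$, the left side equals $\pi(T)\bigl(f_{T+1}-(1-\alpha)^{T+1}f_0\bigr)-\alpha\bar f$. Using $\pi(T)\ge\alpha$, $\bar f\ge0$ and Lemma~\ref{lem:signals}, we conclude that
\[
\bar f\ \ge\ f_{T+1}-\frac3D\OPT.
\]

Let $A_G$ be the expected value that the bidders in $G$ obtain when everyone follows $\alg$. If all coordinates of $z$ are at least $\tau$, then $\Phi(z)=A_G$ by Lemma~\ref{lem:truth}. So Lemma~\ref{lem:signals} gives $f_{T+1}\ge A_G-\OPT/D$. The expected welfare given $G$ is thus at least
\[
(1-\delta_1-\delta_2)\bar f\ \ge\ A_G-\Bigl(\delta_1+\frac5D\Bigr)\OPT\ \ge\ A_G-\eta\cdot\OPT.
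\]
Finally, the average of $A_G$ over $G$ is $\frac kn SW(\alg)$.
\end{proof}

\section{Conclusion and open problems}
\label{sec:concl}

Relaxing truthfulness to equilibrium does not close the gap between mechanisms and algorithms. When types are correlated, an allocation problem can be easy for obedient bidders and yet exponentially hard at every equilibrium of every unsubsidized auction. Recovering a constant fraction of the welfare can require subsidies of $\Theta(n)$ times that welfare.

Several questions remain. When only the expected deficit is bounded, so that side bets are unrestricted, the worst-case loss lies between $\Omega(\sqrt n)$ and $n$. What is its true order? Our valuations have strong complementarities. Is there a constant-factor separation for submodular valuations? Our lower bounds also use valuations of exponential size, and it would be interesting to find a computational analogue for succinct valuations and sealed bids.

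On the positive side, Theorem~\ref{thm:upper} relies on exact equilibrium, on events of exponentially small probability, and on communication that is small only in expectation. Can these be avoided? Finally, which restrictions on correlation, weaker than independence, allow every algorithm to be implemented without loss and without subsidy?

\end{document}
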